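\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Heegaard genus and the optimal spectral gap for hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\HH}{{\bf H}}
\newcommand{\EE}{{\bf E}}
\newcommand{\PP}{{\bf P}}
\newcommand{\RR}{{\cal R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\st}{{\rm st}}
\newcommand{\fix}{{\rm fix}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\dft}{{\rm def}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\maketitle

\section{Introduction}

Suppose that $M$ is an orientable hyperbolic $3$-manifold of finite volume. A {\em tower} over $M$ is a sequence of connected finite covers $M=M_0\leftarrow M_1\leftarrow\cdots$. It is {\em co-final} if the groups $\pi_1(M_i)$ intersect trivially. Its {\em infimal Heegaard gradient} is
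$$\inf_i \frac{\chi^h_-(M_i)}{[\pi_1(M):\pi_1(M_i)]},$$
where $\chi^h_-$ is the least value of $-\chi$ on a Heegaard surface. Write $\lambda_1(M)$ for the spectral gap of the Laplacian. For a finite cover $M'\to M$, let $\lambda(M'/M)$ be the bottom of the {\em new} spectrum: the infimum of $\int|\nabla u|^2/\int|u|^2$ over compactly supported $u\ne0$ whose sum over every fibre vanishes. Thus $\lambda_1(M')=\min\{\lambda_1(M),\lambda(M'/M)\}$.

Long, Lubotzky and Reid \cite{LLR} proved that every $M$ has a co-final family of regular covers with Property $\tau$, that is, with $\lambda_1$ bounded away from zero. By Lackenby \cite{La}, such a family has positive infimal Heegaard gradient. Their method does not specify the size of the gap. The most one can hope for is $1$, the bottom of the spectrum of $\HH^3$, since $\limsup\lambda(M'/M)\le1$ as the degree tends to infinity (by \cite{Ch} if $M$ is closed, and because of the cusps otherwise). Here we show that this value is reached over every $M$:

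\begin{theorem}\label{tower}
Let $M$ be an orientable hyperbolic $3$-manifold of finite volume and let $\eps>0$. There is a co-final tower over $M$ with
$$\lambda(M_i/M_{i-1})\ge 1-\eps/i\qquad\hbox{for all } i\ge1 .$$
In particular, all the $M_i$ have the same spectrum in $[0,1-\eps)$, with the same multiplicities, and $\lambda_1(M_i)\ge\min\{\lambda_1(M),1-\eps\}$.
\end{theorem}

For $\eps<1$ such a tower has Property $\tau$, and so has positive infimal Heegaard gradient. For closed manifolds the bound is explicit.

\begin{corollary}\label{heegaard}
If $M$ is closed, it has a co-final tower whose infimal Heegaard gradient is at least $\min\{\lambda_1(M),1\}\,\vol(M)/24\pi$.
\end{corollary}

Unlike the covers in \cite{LLR}, ours are nested, but they are not claimed to be regular (see \S6). Theorem \ref{tower} comes from iterating the following result.

\begin{theorem}\label{main}
Let $M$ be an orientable hyperbolic $3$-manifold of finite volume, let $\eps>0$, and let $\Sigma$ be a finite set of non-trivial elements of $\pi_1(M)$. There is a connected finite cover $M'$ with $\lambda(M'/M)\ge1-\eps$ and $\pi_1(M')\cap\Sigma=\emptyset$.
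\end{theorem}

\begin{corollary}\label{limit}
Every closed $M$ with $\lambda_1(M)\ge1$ has a sequence of finite covers with volume tending to infinity and $\lambda_1$ tending to $1$.
\end{corollary}

Such $M$ exist: the computations of \cite{BMP} give $\lambda_1\approx29$ for the Meyerhoff manifold. To our knowledge, no sequence of closed hyperbolic $3$-manifolds with $\vol\to\infty$ and $\lambda_1\to1$ was previously known.

Since \cite{LLR}, nested regular families with Property $\tau$ have been obtained from super-strong approximation \cite{BGS,SV}, and expansion in finite groups of Lie type has been made uniform for almost all primes \cite{BB}. These results do not give the sharp constant. For congruence covers of arithmetic manifolds, \cite{BlB} gives $\lambda_1\ge 975/1024$. Explicit gaps for random covers of certain $3$-orbifolds are found in \cite{HPRT}. In dimension two, the optimal gap was reached by Hide and Magee \cite{HM} and by Louder and Magee \cite{LM}. The closest result in dimension three is that of Magee and Thomas \cite{MT}, who obtain the optimal gap for flat unitary bundles over closed $M$, using strongly convergent representations of right-angled Artin groups. As Magee shows in \cite{Ma}, such representations cannot in general be realized by permutations, so that result does not produce covers.

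We do not aim for strong convergence. We cubulate $\pi_1(M)$ using the nearly Fuchsian surfaces of Kahn and Markovic, and build a random permutation action in which each hyperplane reads one coordinate of a vector and adds a random function of it to other coordinates. This is a non-linear relative of the Tits representation, and resembles the Feistel networks of \cite{LR}. Hyperplane stabilizers act with many orbits. That is harmless, because their critical exponent is close to $1$, half of that of the lattice. The analysis uses the trace method of \cite{BS,Fr,Bo}; in particular, the idea of tangles and of removing them by a sieve is Friedman's.

In \S2 we prepare the cubulation. In \S3 we define the covers and deduce the results above from a trace estimate, Proposition \ref{trace}. That estimate is proved in \S5, using the combinatorial lemmas of \S4. Some remaining questions are discussed in \S6.

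\section{Hyperplanes and gates}

Until further notice $M=\HH^3/\Gamma$ is closed and $0<\eps<1/6$ is fixed. We use the following three results.

\medskip\noindent
{\bf (A)}~{\em $\Gamma$ acts freely and cocompactly on a CAT(0) cube complex $X$ whose hyperplane stabilizers are quasiconvex, with critical exponent less than $1+\eps$.} Indeed, for any $\eta>0$, Kahn and Markovic \cite{KM} provide $(1+\eta)$-quasi-Fuchsian surface subgroups whose limit sets approximate any given round circle. By \cite[Theorem 1.4]{BW}, finitely many of these cubulate $\Gamma$, and the hyperplane stabilizers are commensurable with their conjugates (see also \cite{BR}). Their critical exponents tend to $1$ as $\eta\to0$ \cite{As,Su}.

\smallskip\noindent
{\bf (B)}~{\em A product of finitely many quasiconvex subgroups of $\Gamma$ is closed in the profinite topology} \cite{Ag,Mi}.

\smallskip\noindent
{\bf (C)}~{\em A word-quasiconvex subgroup of a right-angled Coxeter group is separable} \cite{Ha}.

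\medskip
Geodesics in $X$ are edge paths, $d$ is the combinatorial metric, and $\nu=\dim X$. Map the vertices of $X$ equivariantly to $\HH^3$, and let $\rho$ be the hyperbolic distance between their images. Fix $c\ge1$ with $\rho\le cd$ and $d\le c\rho+c$. Fix a vertex $o$ and put $|\gamma|=\rho(o,\gamma o)$. The letter $C$ denotes constants which depend only on data already fixed. A $\rho$-ball of radius $r$ has at most $Ce^{2r}$ vertices. By the Morse lemma, if $p_0,\dots,p_j$ lie in order on a geodesic, then
\begin{equation}\label{add}
\textstyle\sum_i\rho(p_{i-1},p_i)\le\rho(p_0,p_j)+Cj .
\end{equation}

The {\em crossing graph} has the hyperplanes as vertices, two being adjacent if they cross. The next definition is a variant of strong separation \cite{BC}.

\medskip\noindent
{\bf Definition:}~{\em A gate is a geodesic of length $R$ whose first and last hyperplanes are at distance at least $4$ in the crossing graph.}

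\begin{lemma}\label{gateless}
If $R$ is large, then for every vertex $p$, at most $Ce^{(1+2\eps)r}$ vertices $p'$ with $\rho(p,p')\le r$ are joined to $p$ by a geodesic containing no gate.
\end{lemma}

\begin{proof}
Let $Q$ be a geodesic of length $R$ from $p$ which is not a gate. Its ends are joined through the carriers of at most four hyperplanes. Carriers are convex, so by hyperbolicity $Q$ lies in a bounded neighbourhood of these hyperplanes. Cutting $Q$ where it leaves each neighbourhood for the last time gives at most four pieces, each having both ends near a single hyperplane. By (A) and (\ref{add}), the sum of $e^{-(1+\eps)\rho(p,p')}$ over the endpoints $p'$ of all such $Q$ is bounded independently of $R$.

Now cut a geodesic of length $T$ with no gate into pieces of length $R$ and a remainder. By (\ref{add}), the corresponding sum is at most $C_RC_1^{T/R}$, where $C_1$ does not depend on $R$. Since $T\le cr+c$, the lemma follows.
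\end{proof}

Fix such an $R$. Given a normal subgroup $\Gamma_1$ of finite index, the {\em type} of a hyperplane, or of a dual edge, is the $\Gamma_1$-orbit of the hyperplane. Let $V$ be the set of types and $D=|V|$. Let $\Lambda$ be the quotient of the crossing graph by $\Gamma_1$, and let $\st(v)$ consist of $v$ and its neighbours in $\Lambda$.

For hyperplanes $W,W'$, the set of $\gamma$ such that $W$ and $\gamma W'$ are at distance at most $j$ in the crossing graph is, by cocompactness, a finite union of translates of products of $j+1$ hyperplane stabilizers. So it is closed, by (B). We may therefore fix $\Gamma_1$ with the following property: {\em if $j\le2$ and two hyperplanes meeting a common ball of radius $R$ have types at distance at most $j$ in $\Lambda$, then they are at distance at most $j$ in the crossing graph.} In particular:
\begin{itemize}
\item the edges at a vertex have distinct types, and two of them span a square exactly when their types are adjacent;
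\item the first and last types of a gate have disjoint stars.
\end{itemize}

The first of these is the specialness condition of \cite{HW}, and has the following standard consequences. Let $G$ be the right-angled Coxeter group of $\Lambda$. The product $\omega(p,p')\in G$ of the types along a path from $p$ to $p'$ depends only on the endpoints. Along a geodesic with types $v_1,v_2,\dots$, any two edges of the same type $v$ are separated by an edge whose type is not in $\st(v)$; otherwise we could slide them together across squares. So geodesics spell reduced words, and $\omega(p,p')=1$ only if $p=p'$. By Tits' solution of the word problem, $\omega(o,\cdot)$ has convex image.

Say that edge $i$ of a geodesic is {\em directly below} edge $j$ if $i<j$ and $v_i\notin\st(v_j)$, and let $\prec$ be the transitive closure of this relation. By sliding across squares, every linear extension of $\prec$ is realized by a geodesic with the same endpoints. It follows that $i\prec j$ if and only if $i<j$ and the two hyperplanes are disjoint. Moreover,
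\begin{equation}\label{neck}
i\prec j\quad\hbox{whenever there is a gate between $i$ and $j$.}
\end{equation}
For if the hyperplanes of $i$ and $j$ crossed, every hyperplane in between would cross one of them, and the two end hyperplanes of the gate would be at distance at most $3$.

Given a normal subgroup $\Gamma_2$ of $\Gamma$ contained in $\Gamma_1$, we call the $\Gamma_2$-orbit of a hyperplane its {\em fine type}.

\begin{lemma}\label{fine}
Given $\ell$, every finite index subgroup of $\Gamma_1$ contains a finite index normal subgroup $\Gamma_2$ of $\Gamma$ such that:
\begin{enumerate}
\item distinct hyperplanes meeting a ball of radius $\ell$ have distinct fine types;
\item if two geodesics $Q,Q'$ have the same sequence of fine types and $Q$ contains a gate, then $Q'\in\Gamma_2Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\gamma\mapsto\omega(o,\gamma o)$ embeds $\Gamma_1$ in $G$ as a quasiconvex subgroup. Let $N$ be the intersection of all subgroups of $G$ of index at most some large number, and put
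$$\Gamma_2=\{\gamma\in\Gamma_1:\omega(p,\gamma p)\in N\}.$$
Every endomorphism of $G$ maps $N$ into itself, so $\Gamma_2$ is independent of $p$ and normal in $\Gamma$. By (C), we can make $\Gamma_2$ lie in any given subgroup of finite index. With (B), this gives (1).

For (2) we may assume that $Q$ is a gate, as the edges at a vertex have distinct types. Choose representatives of the finitely many $\Gamma$-orbits of geodesics of length $R$. After translating, $Q'$ is a representative and $Q=yQ_0$ for a representative $Q_0$. Let $A_1$ (resp.\ $A_R$) be the set of elements of $y\Gamma_1$ taking the first (resp.\ last) hyperplane of $Q_0$ to that of $Q'$. Then $A_1^{-1}A_R$ meets $\Gamma_2$. It is also a double coset of quasiconvex subgroups, from a finite list which does not depend on $\Gamma_2$. By (B) we can choose $\Gamma_2$ to miss every member of the list that does not contain $1$. So $A_1\cap A_R\ne\emptyset$, and some $\gamma\in\Gamma_1$ takes the first and last hyperplanes of $Q$ to those of $Q'$.

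Let $G_1,G_R<G$ be generated by the stars of the first and last types of $Q$. The standard retraction $r:G\to G_1$ kills $G_R$. Let $Q$ start at $p$ and spell $h\in G$. The paths $\gamma Q$ and $Q'$ spell the same word, begin on a common carrier and end on a common carrier. So their initial vertices $z,z'$ satisfy $\omega(z,z')\in G_1\cap hG_Rh^{-1}$. Applying $r$ gives $z=z'$, and hence $\gamma Q=Q'$.

Finally, $Q$ and $\gamma Q$ have the same fine types. So modulo $\Gamma_2$, the element $\gamma$ lies in the $\Gamma_1$-stabilizer of each end hyperplane of $Q$. Thus $\omega(p,\gamma p)\in NG_1\cap NhG_Rh^{-1}$. Since $r(N)\subset N$, applying $r$ shows that this intersection is $N$. Hence $\gamma\in\Gamma_2$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Put $\eps_1=\eps/2c$ and $B(b,K)=3Db(K+1)2^K$. Choose $\ell$ so large that
\begin{equation}\label{ell}
(B(2D,D)\,\ell+1)^\nu\le e^{\eps_1\ell}.
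\end{equation}
Take $\Gamma_2$ as in Lemma \ref{fine} and disjoint from $\Sigma$. Let $k$ be its index in $\Gamma$, and let $A$ be a set of coset representatives. It will be important that $D$ does not depend on $\ell$.

Let $F$ be an ${\bf F}_2$-vector space of cardinality $q$; no constant $C$ will depend on $q$. A {\em state} is an element of $F^V$. A {\em key} is a pair $(w,y)$, where $w$ is a fine type and $y\in F$. For each key $(w,y)$, with $w$ of type $v$, choose a vector $f_{(w,y)}\in F^V$ vanishing on $\st(v)$, uniformly and independently at random. To $w$ we associate the map
$$x\longmapsto x+f_{(w,x_v)}$$
on states. These maps are involutions, and they commute when the types are adjacent. So any state at one vertex of $X$ extends uniquely to a {\em field}: an assignment of states to all vertices which changes across each edge by the map of its fine type. In a field, each hyperplane has a well defined key $(w,x_v)$, where $x$ is the state at any vertex of its carrier.

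The group $\Gamma_2$ permutes the fields, and we coinduce this action to $\Gamma$. Explicitly, let $\Omega$ be the set of families of fields $(\sigma_a)_{a\in\Gamma}$ with $\sigma_{\eta a}(\eta p)=\sigma_a(p)$ for $\eta\in\Gamma_2$, and let $(\gamma\sigma)_a=\sigma_{a\gamma}$. The state $x^a=\sigma_a(ao)$ depends only on $\Gamma_2a$, and these $k$ states freely determine $\sigma$. So $|\Omega|=q^{kD}$. If $P$ is a path from $o$ to $\gamma o$, then
\begin{equation}\label{closed}
\gamma\sigma=\sigma\iff\hbox{for each $a\in A$, carrying $x^a$ along $aP$ gives $x^{a\gamma}$.}
\end{equation}
Write $\fix(\gamma)$ for the number of fixed points of $\gamma$ on $\Omega$. By (\ref{closed}), $\fix(\gamma)\le q^{-D}|\Omega|$ if $\gamma\notin\Gamma_2$.

Everything rests on the following estimate.

\begin{proposition}\label{trace}
Fix $K\ge1$. For each $q$ there are a function $\Phi(f)\ge0$ and a set ${\cal S}\subset\Gamma$ such that:
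\begin{enumerate}
\item $\EE\,\Phi\le C$, and $\PP(\Phi=1)\to1$ as $q\to\infty$;
\item at most $Ce^{(1+5\eps)r}$ elements $\gamma\in{\cal S}$ have $|\gamma|\le r$;
\item $|\EE[\Phi\cdot(\fix(\gamma)-1)]|\le C|\Omega|(1+|\gamma|)^{2K+2}q^{-K}$ for $\gamma\notin{\cal S}$.
\end{enumerate}
\end{proposition}

We postpone its proof to \S5, and first derive the results of \S1.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $M$ is closed, and let $M_f=\Gamma\backslash(\HH^3\times\Omega)$. Let ${\cal B}$ be the operator of integration over balls of radius $L$ in $\HH^3$. The kernel of ${\cal B}^2$ is the volume $\psi(t)$ of the intersection of two such balls with centres $t$ apart. It satisfies $\psi(t)\le Ce^{2L-t}$, and vanishes for $t>2L$. On the new part of $L^2(M_f)$, the non-negative operator ${\cal B}^2$ has trace
$$\Theta(f)=\int_{\cal F}\sum_{\gamma\in\Gamma}\psi({\rm dist}(z,\gamma z))\,(\fix(\gamma)-1)\,dz,$$
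where ${\cal F}$ is a compact fundamental domain. We use Proposition \ref{trace}(3) for $\gamma\notin{\cal S}$, and the bound $|\fix(\gamma)-1|\le|\Omega|$ for $\gamma\in{\cal S}$. For $L\ge1$ this gives
$$\EE[\Phi\,\Theta]\le Cq^{kD}e^{2L}\bigl(e^{10\eps L}+L^{2K+2}q^{-K}e^{2L}\bigr).$$
On an eigenfunction with eigenvalue $1-\theta^2$, where $6\eps\le\theta\le1$, the operator ${\cal B}$ acts by the scalar
$$\frac{4\pi}{\theta}\int_0^L\sinh(\theta t)\sinh t\,dt\ \ge\ C^{-1}e^{(1+6\eps)L}.$$
So the probability that $\Phi=1$ and $M_f$ has a new eigenvalue in $[0,1-36\eps^2]$ is at most
$$Cq^{kD}\bigl(e^{-2\eps L}+L^{2K+2}q^{-K}e^{2L}\bigr).$$
Take $L=(kD/\eps)\log q$ and $K>kD(1+2/\eps)$. Then this bound tends to zero as $q\to\infty$. Hence, with probability tending to one, $\lambda(M_f/M)>1-36\eps^2$, and in particular $M_f$ is connected. For large $q$ some point of $\Omega$ is fixed by no element of $\Sigma$, and we use it as base point. Since $\eps$ was arbitrary, the closed case follows.

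Now suppose that $M$ has cusps, and let $\delta>0$ be small. Choose a smooth $\phi:M\to[0,\pi/2]$ with $|\nabla\phi|^2\le\delta$, supported in the cusps and equal to $\pi/2$ outside a compact set. By Thurston's Dehn surgery theorem \cite{Th}, $M$ has a closed hyperbolic filling $\overline M$ in which no element of $\Sigma$ dies, and in which a neighbourhood of the support of $\cos\phi$ is $(1+\delta)$-bi-Lipschitz embedded. The closed case gives a cover of $\overline M$ with new spectrum at least $1-\delta$, whose group avoids the image of $\Sigma$. Let $M'$ be the induced cover of $M$, which is connected. If $u$ is compactly supported on $M'$ with fibre sums zero, then
$$\int|\nabla u|^2\ge\int|\nabla(u\cos\phi)|^2+\int|\nabla(u\sin\phi)|^2-\delta\int|u|^2 .$$
The function $u\cos\phi$ can be transferred to the cover of $\overline M$, and still has fibre sums zero. The function $u\sin\phi$ is supported in the cusps, where every Rayleigh quotient is at least $1$. Hence $\lambda(M'/M)\ge(1-\delta)(1+\delta)^{-8}-\delta$.
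\end{proof}

\begin{proof}[Proof of Theorem \ref{tower} and the corollaries]
Enumerate the non-trivial elements of $\pi_1(M)$. To obtain $M_i$, apply Theorem \ref{main} to $M_{i-1}$ with $\eps/i$, letting $\Sigma$ consist of the first element on the list which lies in $\pi_1(M_{i-1})$. The space $L^2(M_i)$ is the sum of $L^2(M)$ and the new parts at each step, so Theorem \ref{tower} follows.

For Corollary \ref{heegaard}, take $\eps=1/20$ and put $\lambda=\min\{\lambda_1(M),1\}$. Buser's inequality \cite{Bu} says that the Cheeger constant $h$ of $M_i$ satisfies $\lambda_1(M_i)\le4h+10h^2$. As $\lambda_1(M_i)\ge19\lambda/20$, this forces $h\ge\lambda/6$. Now use Lackenby's inequality $h\le4\pi\chi^h_-(M_i)/\vol(M_i)$ \cite[Theorem 4.1]{La}.

For Corollary \ref{limit}, apply Theorem \ref{main} with $\eps\to0$ and with sets $\Sigma$ that exhaust the non-trivial elements. The degrees then tend to infinity.
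\end{proof}

\section{Histories}

We return to closed $M$. By (\ref{closed}), we must follow states along several geodesics at once and keep track of repeated keys.

Fix $f$. A {\em history} consists of the following data:
\begin{itemize}
\item finitely many geodesics, called {\em strands}, each with an initial state;
\item a linear order on their edges, called {\em positions}, which extends the order along each strand;
\item a set of {\em ghost} positions $i$, each with a vector $u_i\in F^V$ vanishing on $\st(v_i)$, where $v_i$ is the type of $i$. The other positions are {\em real}.
\end{itemize}
We carry the state along each strand. If we reach a position $i$ of fine type $w$ in state $x$, then the {\em key} of $i$ is $(w,x_{v_i})$. We add to $x$ the value of $f$ at this key if $i$ is real, and we add $u_i$ if $i$ is a ghost.

The {\em symbol} $\langle i\rangle$ is the key of $i$ if $i$ is real, and is $i$ itself if $i$ is a ghost. Each strand also has a symbol called its {\em origin}. Origins are distinct unless we say otherwise, and may be shared only by strands with the same initial state. In the ${\bf F}_2$-vector space whose basis consists of the pairs $[\hbox{symbol},\hbox{type}]$, define the {\em label} of $i$ to be
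$$\mu_i=[\hbox{origin},v_i]+\sum_{j\ {\rm directly\ below}\ i}[\langle j\rangle,v_i].$$
Here, and in every use of $\prec$, the positions compared lie on one strand. Substituting the coordinates of the actual vectors turns $\mu_i$ into the second entry of the key of $i$.

A {\em relation} is a vector $\mu_i+\mu_j$, where $i$ and $j$ have the same key. The {\em rank} of the history is the dimension of the span $\RR$ of its relations. Go through the positions in order, and call a position a {\em break} if the span of the relations seen so far grows there. It grows by exactly one dimension, so the number of breaks is the rank. For each break, choose an earlier position with the same key as its {\em partner}.

Two positions of the same fine type have the same key if and only if their labels agree modulo the relations seen up to the later of the two. So, by induction, the {\em pattern} of the history (which positions share a key) is determined by the strands, the set of ghosts, and the breaks with their partners. The pattern up to a given position depends only on these data up to that position.

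An interval $J$ of positions is {\em quiet} if it contains no break, except possibly its first position. A history of rank at most $K$ is a union of at most $K+1$ quiet intervals. Given a quiet $J$, call a position in $J$, and also its symbol, {\em new} if that symbol does not occur before $J$. No relation seen up to the end of $J$ involves a new symbol. For $i\in J$, let $H(i)$ be the set of new positions $j\prec i$.

\begin{lemma}\label{quiet}
Let $J$ be quiet.
\begin{enumerate}
\item The new positions on any one strand have distinct symbols.
\item If $i\in J$ and $H(i)\ne\emptyset$, then the key of $i$ does not occur before $J$. In particular, $i$ is new.
\item If $i,i'\in J$ have the same key, then there is a bijection $H(i)\to H(i')$ preserving symbols and $\prec$.
\end{enumerate}
\end{lemma}

\begin{proof}
Observe that if $\mu_t$ involves a new symbol, then the key of $t$ cannot occur before $J$, since otherwise a relation would involve that symbol.

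Suppose that $j$ is the first position on its strand to repeat a new symbol, say that of $i$. Then $i$ and $j$ have the same key and the same type $v$. Some $t$ between them has type outside $\st(v)$. The symbol $\langle i\rangle$ occurs exactly once before $t$ on the strand, so it appears in $\mu_t$, and therefore $t$ is new. But $\langle t\rangle$ occurs exactly once before $j$ on the strand, so it appears in the relation $\mu_i+\mu_j$. This contradiction proves (1).

By (1), the new symbols in $\mu_i$ are exactly those of the new positions directly below $i$. Our first observation, applied along a chain, now gives (2). If $i$ and $i'$ have the same key, then $\mu_i$ and $\mu_{i'}$ involve the same new symbols. So the new positions directly below $i$ correspond, by their symbols, to those directly below $i'$. Corresponding positions again have the same key, and (3) follows by induction.
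\end{proof}

If a key occurs in a history, its labels agree modulo $\RR$. The next lemma says that a short path can meet only linearly many known keys without creating a break.

\begin{lemma}\label{linear}
Consider a history with at most $b$ strands and rank at most $K$. Let $s\ge1$, and choose a vector $\xi_v$ for each $v\in V$. Consider the keys of real positions $i$ for which $\mu_i$ is congruent modulo $\RR$ to $\xi_{v_i}$ plus a sum of at most $s$ basis vectors. There are at most $B(b,K)s$ such keys.
\end{lemma}

\begin{proof}
Represent each key by the first real position at which it occurs. This position is new in its quiet interval. Sort the representatives by interval, strand, type $v$ and the element of $\RR$ used. This gives at most $(K+1)bD2^K$ classes.

Let $i_1<\dots<i_n$ form one class. Then $\mu_{i_1}+\mu_{i_n}$ is a sum of at most $2s$ basis vectors. On the other hand, it is the sum of $[\langle t\rangle,v]$ over the positions $t$ on the strand between $i_1$ and $i_n$ whose type is outside $\st(v)$. There are at least $n-1$ such $t$. By Lemma \ref{quiet} they are new and have distinct symbols. So $n\le2s+1\le3s$.
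\end{proof}

The {\em entries} of a key $(w,y)$ of type $v$ are $y$ and the coordinates of $f_{(w,y)}$ outside $\st(v)$. For a set $U$ of keys, list all their entries, with repetitions. Let $\dft(U)$ be the dimension of the space of ${\bf F}_2$-linear dependencies in this list, minus $|U|$.

\medskip\noindent
{\bf Definition:}~{\em A tangle is a set $U$ of keys with $\dft(U)\ge1$. We call $f$ $m$-tangle-free if there is no tangle of size at most $m$.}

\begin{lemma}\label{route}
Let $f$ be $m$-tangle-free. Fix a field, a vertex $p$ and a set $U$ of at most $m$ keys. Let $Z$ be the set of vertices $z$ with $d(p,z)\le s$ such that every hyperplane separating $p$ from $z$ has its key in $U$. Then $|Z|\le(m+1)^\nu e^{\eps_1(s+\ell)}$.
\end{lemma}

\begin{proof}
Regard all geodesics from $p$ to $Z$ as strands with a common origin and no ghosts. Let $\RR$ be the span of their relations, and let $m'\le m$ be the number of keys that occur. Each position gives a linear equation, saying that $\mu_i$ evaluates to the second entry of its key. The unknowns are the entries of the $m'$ keys and the $D$ coordinates of the state at $p$. These equations span a space of dimension $m'+\dim\RR$. Eliminating the state leaves at least $m'+\dim\RR-D$ independent dependencies among the entries. As there is no tangle, $\dim\RR\le D$.

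So $\RR$ is already the relation space of a history ${\cal H}$ formed by at most $2D$ of these strands. Further strands appended after ${\cal H}$ contain no breaks, and form a quiet interval. By Lemma \ref{quiet}(2), any position above a new one is new. Hence each $z\in Z$ is reached by a geodesic which first runs from $p$ to a vertex $z'$ using only keys of ${\cal H}$, and then runs from $z'$ to $z$ using only new keys.

To count the vertices $z'$, cut the first part into at most $s/\ell+1$ pieces of length at most $\ell$. Given the start of a piece, Lemma \ref{linear} applied to ${\cal H}$ confines the keys on that piece to a set of size at most $B(2D,D)\ell$. By Lemma \ref{fine}(1), the same bound holds for its hyperplanes. The end of the piece is determined by its $\prec$-maximal hyperplanes. These cross pairwise, so there are at most $\nu$ of them. By (\ref{ell}), there are at most $e^{\eps_1(s+\ell)}$ vertices $z'$.

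Given $z'$, the vertex $z$ is determined by the keys of the $\prec$-maximal new positions, for which there are at most $(m+1)^\nu$ choices. Indeed, suppose that $z$ and $\tilde z$ give the same keys, and append both geodesics to ${\cal H}$. By Lemma \ref{quiet}(3), their new parts have the same symbols in the same partial order. So $\omega(z',z)=\omega(z',\tilde z)$, and $z=\tilde z$.
\end{proof}

\section{Proof of Proposition \ref{trace}}

Given $K$, choose $s$ so large that $m=B(k,K)s$ satisfies
\begin{equation}\label{ess}
(m+1)^\nu e^{\eps_1(s+\ell)}\le e^{2\eps_1s}.
\end{equation}
From now on, tangle-free means $m$-tangle-free. We first construct $\Phi$.

\begin{lemma}\label{weight}
There are an integer $\kappa$, independent of $q$, and a function $\Phi(f)\ge0$ with the following properties. It is a sum of functions each depending on the values of $f$ at a fixed set of at most $\kappa$ keys. It equals $1$ if $f$ is tangle-free. If ${\cal T}$ is the event that $f$ is not tangle-free, then $\PP({\cal T})\le C/q$ and $\EE[\Phi\,1_{\cal T}]\le Cq^{-K}$.
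\end{lemma}

\begin{proof}
The expected number of sets of $u$ keys with $\dft\ge j$ is $O_u(q^{-j})$. To see this, fix the fine types and a space of $u+j$ dependencies, in boundedly many ways. If there are $u+e$ entries in all, then the dependencies have $q^{e-j}$ solutions. Each solution with distinct keys is realized by $f$ with probability $q^{-e}$. In particular, $\PP({\cal T})\le C/q$.

Let $t$ be the number of inclusion-minimal tangles of size at most $m$, and put
$$r=2^{Km},\qquad \Phi=\binom{t-1}{r}^2,\qquad\kappa=2rm .$$
Then $\Phi$ is a polynomial in $t$ of degree $2r$, so it has the required form. It equals $1$ at $t=0$ and vanishes for $1\le t\le r$. Therefore
$$\Phi\,1_{\cal T}\le C\sum_{j=r+1}^{2r}\binom tj .$$

The dependencies common to $U$ and $U'$ are those of $U\cap U'$, so
$$\dft(U\cup U')\ge\dft(U)+\dft(U')-\dft(U\cap U').$$
Thus adding to $U$ a minimal tangle not contained in $U$ raises $\dft$ by at least $1$. A union of fewer than $K$ of our tangles has at most $r$ subsets. So when more than $r$ of them are added one at a time, $\dft$ rises at least $K$ times. By the first paragraph, $\EE\binom tj\le Cq^{-K}$ for $r<j\le2r$.
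\end{proof}

This proves part (1) of the proposition. We now define ${\cal S}$. Put
$$E=\kappa+2K+(2K+1)(4k+4k^2),$$
and fix an integer $n\ge c^2E/\eps$. Order the edges at each vertex of $X$ in a $\Gamma$-invariant way. For $\gamma\in\Gamma$, let $P=(p_0,\dots,p_T)$ be the lexicographically least geodesic from $o$ to $\gamma o$. Each subpath of $P$ is also lexicographically least, so it is determined by its endpoints.

Cut $P$ into $n$ subpaths whose lengths differ by at most one. In each of these that contains a gate, {\em mark} the first gate, and call the part from the start of the first gate to the end of the last gate a {\em core}. The rest of $P$ consists of at most $2n$ subpaths without gates.

For a set $S$ of marked gates, a {\em $(\gamma,S)$-history} is a history with strands $aP$ $(a\in A)$, whose ghosts are the positions lying over the gates in $S$. Its positions are ordered first by {\em time}, meaning their place along $P$, and then by strand. It is {\em tame} if $f$ is tangle-free and the rank is at most $K$. A marked gate is {\em fresh} if each of the $kR$ positions over it has a key which occurs at no other position. Let ${\cal S}$ be the set of $\gamma$ such that either $P$ has no marked gate, or some tame $(\gamma,S)$-history has at most $\kappa$ fresh gates.

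\begin{proof}[Proof of Proposition \ref{trace}(3)]
Let $\gamma\notin{\cal S}$. Choose $f$, the initial states $x^a$, and vectors $u_i$ for all positions over marked gates, uniformly and independently. For each $S$ these define a $(\gamma,S)$-history. Let $I_S$ be the indicator of the event that, for every $a$, the strand $aP$ ends in the state $x^{a\gamma}$.

By (\ref{closed}), $\EE[I_\emptyset\mid f]=\fix(\gamma)/|\Omega|$. The first and last types of a gate have disjoint stars. So after a ghost gate the $k$ states are uniformly distributed, independently of $f$ and the initial states, and the later steps are bijections. Thus $\EE[I_S\mid f]=1/|\Omega|$ for $S\ne\emptyset$. Since there is at least one marked gate,
\begin{equation}\label{alt}
\EE[\Phi\cdot(\fix(\gamma)-1)]=|\Omega|\sum_S(-1)^{|S|}\,\EE[\Phi I_S].
\end{equation}

The histories with more than $\kappa$ fresh gates contribute zero to (\ref{alt}). To see this, consider a summand of $\Phi$ which depends on a set $U$ of at most $\kappa$ keys. Distinct fresh gates have disjoint sets of keys, so there is a first fresh gate whose keys avoid $U$. Move this gate into or out of $S$. At each position $i$ over it, exchange $u_i$ with the value of $f$ at the key of $i$. By freshness, every state and key in the history is unchanged. We thus obtain a measure-preserving involution which preserves the summand and the indicator, and reverses the sign.

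Since $\gamma\notin{\cal S}$, the remaining histories are not tame. By Lemma \ref{weight}, their contribution to each $\EE[\Phi I_S]$ is at most $Cq^{-K}+\PP({\rm rank}>K)$. To bound this probability, assign an independent uniform vector to each position, and let a position use its own vector when its symbol appears for the first time. This produces histories with the same distribution. There are at most $(kT)^{2K+2}$ possible lists of the first $K+1$ breaks and their partners. Each list determines the pattern up to its last break, and so imposes $K+1$ fixed independent linear equations on independent uniform elements of $F$. Hence
$$\PP({\rm rank}>K)\le(kT)^{2K+2}q^{-K-1}.$$
There are at most $2^n$ sets $S$, so (3) follows.
\end{proof}

It remains to count ${\cal S}$. The idea is that at least half of the total length of the cores can be reconstructed at almost no cost, reading $P$ from a suitable end.

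Fix a tame $(\gamma,S)$-history with at most $\kappa$ fresh gates. Reading it backwards gives a history with the same keys. Its rank is also the same, since expressing the final states in terms of the initial ones is an invertible change of basis. Delete the at most $2K$ times at which there is a break in either direction. This leaves at most $2K+1$ intervals $J$, each quiet in both directions. We call a core {\em forward cheap} if it lies in such a $J$ and one of the following holds.
\begin{itemize}
\item[(i)] On some strand, none of its positions is new.
\item[(ii)] There are $g\in\Gamma\setminus\{1\}$ and $\Delta\ge0$ such that $d(gp_t,p_{t-\Delta})\le C_0$ for all its vertices $p_t$.
\end{itemize}
Here $C_0$ is a constant such that geodesics in $X$ with the same endpoints $C_0$-fellow-travel synchronously. {\em Backward cheap} is defined in the same way for the reversed history; in (ii) this means that $\Delta\le0$.

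\begin{lemma}\label{cheap}
All but at most $E$ cores are forward cheap or backward cheap.
\end{lemma}

\begin{proof}
Discard the cores whose marked gate is fresh, and those containing a deleted time. There are at most $\kappa+2K$ of these. Fix $J$, and number consecutively all the cores that it contains. Each remaining core has a position, on some strand $a$, whose key also occurs elsewhere. We distinguish three cases.

Suppose that the key occurs before $J$. Let $n_1$ be the last core in $J$ which has a position $i$ on strand $a$ whose key occurs before $J$. By Lemma \ref{quiet}(2), $H(i)=\emptyset$. By (\ref{neck}), the cores numbered at most $n_1-2$ then have no new position on strand $a$, so they satisfy (i). We discard two cores for each $a$. The case in which the key occurs after $J$ is symmetric.

In the last case, the key does not occur before $J$, and occurs at another position of $J$, on a strand $b$. Both positions are new. We have $b\ne a$: otherwise the two positions, having the same type, would be comparable, and their sets $H$ would have different sizes, contrary to Lemma \ref{quiet}(3).

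Fix $(a,b)$, and let $n_0$ and $n_1$ be the first and last cores in $J$ having such a position on strand $a$. Let $i$ be such a position in core $n_1$, and let $i'$ be a position of $J$ on strand $b$ with the same key. Discard the cores $n_0,n_0+1,n_1-1,n_1$. We show that any core $P_0$ numbered between $n_0+2$ and $n_1-2$ satisfies (ii), with $\Delta$ of one sign or the other.

Let $I$ be the set of positions on strand $a$ which are neither in $H(i)$ nor above an element of $H(i)$. By Lemma \ref{quiet}(2), both $I$ and $I\cup H(i)$ are closed downwards under $\prec$. So some geodesic from $ao$ to $a\gamma o$ crosses first the hyperplanes of $I$, then those of $H(i)$ in their original order, and then the rest. Let $Q$ be its middle part. Define $I'$ and $Q'$ in the same way on strand $b$, with $H(i')$ ordered by the bijection of Lemma \ref{quiet}(3). Then $Q$ and $Q'$ have the same sequence of fine types.

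Core $n_0$ contains an element of $H(i)$, so by (\ref{neck}) all of $I$ precedes $P_0$. Also, every position on strand $a$ up to the end of $P_0$ is below $i$, and so lies in $I$ or in $H(i)$. It follows that $aP_0$ is a subpath of $Q$. In particular $Q$ contains a gate, and Lemma \ref{fine}(2) gives $\eta\in\Gamma_2$ with $\eta Q=Q'$.

Put $g=b^{-1}\eta a$, which is non-trivial because $a$ and $b$ lie in different cosets. Put $\Delta=|I|-|I'|$. For each vertex $p_t$ of $P_0$, the vertex $gp_t$ lies on a geodesic from $o$ to $\gamma o$, at distance $t-\Delta$ from $o$. Hence $d(gp_t,p_{t-\Delta})\le C_0$. In all, we have discarded at most $4k+4k^2$ cores for each $J$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{trace}(2)]
Let $\gamma\in{\cal S}$ with $|\gamma|\le r$. If $P$ has no marked gate, it consists only of pieces without gates, and the count below applies with no cores. Otherwise, choose a history as above. Label each core as forward cheap, backward cheap or exceptional, with at most $E$ exceptional ones.

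Let $r_+$, $r_-$ and $r_0$ be the total $\rho$-lengths of the forward cheap cores, the backward cheap cores and the pieces without gates. By (\ref{add}), $r_++r_-+r_0\le r+C$. By the choice of $n$, the exceptional cores have total $\rho$-length at most $\eps r+C$. We count those $\gamma$ with $r_+\ge r_-$. The others are counted in the same way, by reading $\gamma^{-1}P$ backwards from $o$.

Record the following data: the length $T$; the times at which the pieces begin and end; their $\rho$-lengths, rounded up; their labels, including the alternative (i) or (ii) and the strand in (i); the times of the gates in $S$; and the forward breaks with their partners. There are at most $C(1+r)^C$ possibilities for these data. Given them, we reconstruct $P$ one piece at a time, by choosing the next endpoint. For a piece of $\rho$-length $t$ there are always at most $Ce^{2t}$ choices. If it has no gate there are at most $Ce^{(1+2\eps)t}$, by Lemma \ref{gateless}.

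\medskip\noindent
{\bf Claim:}~{\em For a forward cheap core of $\rho$-length $t$, there are at most $C(1+r)^2e^{\eps t}$ choices.}

\medskip
Suppose that the core satisfies (i) on strand $a$. The data and the part of $P$ already chosen determine the pattern and the labels before the core. Pick one tame history consistent with them, as a model, and let $\sigma$ be the field which extends its state on strand $a$ at the start of the core.

Consider any candidate for the core. Each of its positions on strand $a$ is real and has the key of an earlier real position lying before $J$. Since $J$ contains no break, the two labels agree modulo the relations seen before $J$, and these relations hold in the model. By induction along the core, the hyperplane at each position therefore has, in $\sigma$, the model's key at that earlier position.

Cut the core into pieces of length at most $s$. Given the path up to the start of a piece, Lemma \ref{linear}, applied to the model before the core, confines the $\sigma$-keys on that piece to a set of size at most $B(k,K)s=m$. By Lemma \ref{route} and (\ref{ess}), the piece has at most $e^{2\eps_1s}$ possible endpoints. Since $2\eps_1d\le\eps\rho+\eps$, this gives at most $Ce^{\eps t}$ choices for the core.

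Now suppose that the core runs from $p_u$ to $p_{u'}$ and satisfies (ii). The vertex $gp_u$ lies within $C_0$ of the path already chosen, so there are at most $C(1+r)$ choices of $g$. If $u'-\Delta\le u$, the same is true of $gp_{u'}$, which leaves at most $C(1+r)$ choices of $p_{u'}$. Otherwise (ii) applies at both $u'$ and $u'-\Delta$, and (\ref{add}) gives
$$\rho(p_{u'},g^2p_{u'})\ge2\rho(p_{u'},gp_{u'})-C .$$
Translation lengths in $\Gamma$ are bounded below. So a non-trivial element moves a point at distance $y$ from its axis by its translation length plus $2y+O(1)$. Applied to $g$ and $g^2$, this shows that $p_{u'}$ lies within a bounded distance of the axis of $g$. Again there are at most $C(1+r)$ choices, and the claim is proved.

\medskip
Multiplying the bounds for all the pieces, the number of $\gamma$ is at most
$$C(1+r)^C\exp\bigl((1+2\eps)r_0+\eps r_++2r_-+2\eps r\bigr).$$
As $r_-\le r_+$, the exponent is at most $(1+4\eps)r+C$. This proves (2), and completes the proof of Proposition \ref{trace}.
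\end{proof}

\section{Final Remarks}

\noindent{\bf 1.}~We have not proved Theorem \ref{tower} for regular covers, and the argument gives no control over the Galois closures of our covers. Whether the covers can be taken regular is the natural remaining question. The analogous problem for random Cayley graphs of symmetric groups is discussed in \cite{Ma}.

\medskip\noindent
{\bf 2.}~The permutation representations on $\Omega$ do not converge strongly to the regular representation. The stabilizer in $\Gamma_2$ of a hyperplane is non-amenable, and it preserves the key of that hyperplane in the field $\sigma_1$, so it has at least $q$ orbits. We do not know whether closed hyperbolic $3$-manifold groups always have strongly convergent permutation representations.

\medskip\noindent
{\bf 3.}~Dimension three is the limit of the method. For a cocompact lattice acting on $\HH^n$, one would need hyperplane stabilizers with critical exponent close to $(n-1)/2$. A limit set which separates $S^{n-1}$ has dimension at least $n-2$, and $n-2\le(n-1)/2$ only when $n\le3$.

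\bigskip\noindent
{\bf Abstract} For every $\eps>0$, each orientable hyperbolic $3$-manifold of finite volume has a co-final tower of finite covers with no new Laplace eigenvalue below $1-\eps$. The constant $1$ is optimal. This gives an explicit lower bound for the Heegaard gradient of such towers over closed manifolds, and closed hyperbolic $3$-manifolds of growing volume whose first eigenvalue tends to $1$.

\end{document}
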